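# Fontaine's ramification conjecture and the exact ramification of crystalline and semi-stable lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Fontaine's 1985 conjecture on the ramification of $H^r(X_{\bar K},\mathbb Z/p^n)$ for $X$ with good reduction, with no restriction on $p$, $n$, $r$ or $K$. We also determine exactly the largest ramification break of $T/p^nT$ when $T$ ranges over crystalline lattices, over semi-stable lattices, or over the lattices attached to weak $(\varphi,\hat G)$-modules. The semi-stable result proves and sharpens a conjecture of Caruso and Liu.

## 1. Introduction

Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field $k$ of characteristic $p$. Fix a uniformizer $\pi$ and compatible $p^j$-th roots $\pi_j$, and put $K_j=K(\pi_j)$. Normalize $v(\pi)=1$, and set $e=v(p)$ and $e_0=e/(p-1)$. The cyclotomic character has Hodge–Tate weight $1$.

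We use Fontaine's numbering $G^{(\mu)}=G_K^{\mu-1}$ of the upper ramification groups. For a finite $G_K$-module $U$, let $\mu(U)\ge 0$ be the least number such that $G^{(\mu)}$ acts trivially on $U$ for all $\mu>\mu(U)$. Fix integers $n,r\ge1$.

Ozeki's paper [Oz] is part of the programme of describing Galois-stable lattices $T$ by linear algebra, without restrictions on $e$ or on the weights. A main purpose of that programme is to control the finite modules $T/p^nT$. One of the oldest questions about them is the following.

**Conjecture (Fontaine [F1]).** Let $X$ be proper and smooth over $\mathcal O_K$. Let $U$ be $H^r_{\text{ét}}(X_{\bar K},\mathbb Z/p^n)$, or a quotient, killed by $p^n$, of two stable lattices in $H^r_{\text{ét}}(X_{\bar K},\mathbb Q_p)$. Then
$$\mu(U)\le e\Big(n+\frac r{p-1}\Big).$$

### Previous results

* Fontaine [F1] proved the bound with $r=1$ for finite flat group schemes.
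* Fontaine [F3] (for $n=1$) and Abrashkin [Ab] treated $e=1$, $r<p-1$.
* For semi-stable lattices with weights in $[0,r]$ and $1<r<p-1$, Hattori [Ha] proved the bound $e(n+\frac r{p-1})+1-p^{-n}$.
* For $p$ odd and all $r$, Caruso and Liu [CL] proved the semi-stable bound
$$1+e(n+\alpha')+\max\{e\beta'-p^{-n-\alpha'},\,e_0\},\tag{1.1}$$
where $\frac{nr}{p-1}=p^{\alpha'}\beta'$ with $\alpha'\in\mathbb N$ and $\frac1p<\beta'\le1$. They conjectured that $nr$ can be replaced by $r$. Caruso [Ca] obtained $e(n+\log_pr)$ up to a constant depending on $K$.
* Čoupek [Co] obtained bounds of similar shape for $H^r_{\text{ét}}(X_{\bar K},\mathbb F_p)$, with an improvement when $e=1$.

Where they apply, the logarithmic bounds imply Fontaine's inequality for large $r$. To my knowledge both conjectures were open in general. I have cited the literature from memory.

### New results

Put
$$\alpha=\lfloor\log_pr\rfloor,\qquad B=e\Big(n+\alpha+\frac{r}{p^\alpha(p-1)}\Big).$$
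The sequence $a+r/(p^a(p-1))$ has successive differences $1-r/p^{a+1}$. Hence $B\le e(n+\frac r{p-1})$, with equality exactly when $r\le p$.

**Theorem 1.** For all $p,K,n,r$:

1. If $T$ is a stable lattice in a crystalline representation with weights in $[0,r]$, then $\mu(T/p^n)\le B$.
2. If $\mathfrak X$ is a proper smooth formal scheme over $\mathcal O_K$, with geometric generic fibre $\mathfrak X_C$, then $\mu(H^r_{\text{ét}}(\mathfrak X_C,\mathbb Z/p^n))\le B$.
3. Equality holds in (1) for some $T$.In particular, Fontaine's conjecture is true.

**Theorem 2.** The maximum of $\mu(T/p^n)$ over stable lattices in semi-stable representations with weights in $[0,r]$ is
$$B+1\quad\text{if } r=p^\alpha,\qquad\qquad B+1-p^{-\alpha-1}\quad\text{otherwise}.$$
The Caruso–Liu conjecture is true.

Following [Oz], let $\mathcal C^r_\ell$ be the category of free $\mathbb Z_p$-representations $T$ of $G_K$ such that $T[1/p]$ agrees on $G_{K_\ell}$ with a semi-stable representation of $G_K$ with weights in $[0,r]$. Let $p^{m_0}$ and $p^m$ be the numbers of $p$-power roots of unity in $K$ and in $K^{\rm ur}$. Ozeki proved that weak $(\varphi,\hat G)$-modules of height $\le r$ classify $\mathcal C^r_{m_0}$. By Gao [Ga] together with [Oz], $\mathcal C^r_m$ consists of all lattices of $E$-height $\le r$. Theorem 2 covers $\ell=0$.

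**Theorem 3.** For $1\le\ell\le m$, the maximum of $\mu(T/p^n)$ over $T\in\mathcal C^r_\ell$ is $1+e(\ell+n+\alpha)+e_0$.

I do not treat torsion cohomology in the case of semi-stable reduction, and I do not claim that Theorem 1(2) is sharp.

### Method

An element of $G^{(\mu)}$ is joined to the identity by a polynomial path modulo $\pi^\mu$. This is the viewpoint of [F1] and of Abbes–Saito [AS]. The main new step is to lift the path to a prismatic envelope and to show that solutions of Frobenius equations are essentially constant along it.

The use of approximate solutions in truncated Witt vectors goes back to [Ab, Ha, CL, Ca]. The extremal examples use the polylogarithm extensions of Deligne and Beilinson.

### Conventions

Let $C=\widehat{\bar K}$ and $\mathfrak a_\mu=\{x\in\mathcal O_C:v(x)\ge\mu\}$. The valuation of a polynomial or series is the infimum of the valuations of its coefficients.

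Passing to $\widehat{K^{\rm ur}}$ preserves our hypotheses and the groups $G^{(\mu)}$ for $\mu>0$. So **in §§2–5 we assume that $k$ is algebraically closed**. Put $W=W(k)$.

## 2. Ramification and paths

Let $L/K$ be finite Galois. Let $\varpi$ be a uniformizer of $L$, with minimal polynomial $f$ over $K$. Put
$$i(g)=v(g\varpi-\varpi),\qquad \mu_L(g)=\sum_{\sigma\in{\rm Gal}(L/K)}\min\{i(g),i(\sigma)\}.$$
By [Se, IV §3], the image of $G^{(\mu)}$ in ${\rm Gal}(L/K)$ is $\{g:\mu_L(g)\ge\mu\}$. If $L\neq K$, the largest break is therefore
$$\mu_L=v(\mathfrak D_{L/K})+\max_{g\ne1}i(g).\tag{2.1}$$
Thus all our upper bounds are also strict upper bounds for the valuation of the different.

Fix $g$. For $y\in\mathcal O_L$, choose $Y\in\mathcal O_K[X]$ with $y=Y(\varpi)$, and define the *path*
$$y(t)=Y\big(\varpi+t(g\varpi-\varpi)\big)\in\mathcal O_C[t].$$
It satisfies $y(0)=y$ and $y(1)=gy$.

**Lemma 2.1.** If $0<\mu\le\mu_L(g)$, then $y\mapsto y(t)$ defines an $\mathcal O_K$-algebra map $\mathcal O_L\to(\mathcal O_C/\mathfrak a_\mu)[t]$.

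*Proof.* We have $\mathcal O_L=\mathcal O_K[X]/f$, and $\prod_\sigma(\varpi-\sigma\varpi+t(g\varpi-\varpi))$ has valuation $\mu_L(g)$. ∎

**Lemma 2.2.** Let $0\neq\beta\in tC[t]$, let $j\ge1$, and put $F=(1+\beta)^{p^j}-1$.

(a) For $0\le s\le j$ we have $v(F)\le p^{j-s}v(\beta)+es$.

(b) If $v(F)=v(F'(0))$, then $v(\beta)=v(\beta'(0))\ge e_0$. In particular $v(F)\ge ej+e_0$.

*Proof.* Factoring $F$ gives
$$v(F)=\sum_{\xi^{p^j}=1}\min\{v(\beta),v(1-\xi)\}.$$
For (a), bound the terms with $\xi^{p^{j-s}}=1$ by $v(\beta)$, and the others by $v(1-\xi)$.

In (b) we have $ej+v(\beta'(0))=v(F)\le ej+v(\beta)$. This forces equality, and hence $v(\beta)\ge v(1-\xi)$ for every $\xi\ne1$. ∎

## 3. Rigidity of Frobenius equations

Let $R=\mathcal O_C^\flat$, with maximal ideal $\mathfrak m$ and valuation $v(x)=v(x^\sharp)$. Put $A=W(R)$ and $A_n=A/p^n$, and let $\theta:A\to\mathcal O_C$ be the usual map. Embed $\mathfrak S=W[[u]]$ in $A$ by $u\mapsto[\pi^\flat]$, where $\pi^\flat=(\pi_j)$. The minimal polynomial $E(u)$ of $\pi$ over $W$ generates $\ker\theta$.

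Let $\epsilon\in R$ be a compatible system of primitive $p$-power roots of unity, and put $\omega=[\epsilon^{1/p}]-1$. Then $\varphi(\omega)A=E\omega A$. Both $E$ and $\omega$ are nonzerodivisors in $A_n$. Define
$$\Theta=pre_0,\qquad \mathfrak n=\omega^rW_n(\mathfrak m),\qquad \bar A=A_n/\varphi(\mathfrak n),\qquad \mathcal T=\bar A[t^{1/p^\infty}].$$
We have $\varphi(\mathfrak n)=E^r\mathfrak n\subset\mathfrak n$. So $\varphi$ acts on $\mathcal T$, with $\varphi(t)=t^p$.

For a perfect $R$-algebra $R_1$ and $c\in R$, we shall repeatedly use
$$\ker\big(W(R_1)\to W(R_1/c)\big)=\Big\{\sum_{i\geq 0} p^i[c^{1/p^i}][y_i]:y_i\in R_1\Big\}.\tag{3.1}$$

**Lemma 3.1.** Let $\nu\in\{0,1\}$ and $c\in R$, with $v(c)>p^{n-1}(\Theta-\nu)$. Then $u^\nu p^i[c^{1/p^i}]\in\varphi(\mathfrak n)$ for all $i\ge0$.

*Proof.* Write $\varphi(\omega)=\sum p^j[x_j]$. Then $x_0=\epsilon-1$ has valuation $pe_0$. By (3.1), $v(x_j)\ge pe_0/p^j$, so $v(x_j/x_0)\ge-ej$.

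Let $z=p/u^e$, a nilpotent element of $W_n(C^\flat)$. We have shown that $\varphi(\omega)\in[x_0](1+zA_n[z])$. Hence $\varphi(\omega)^{-r}\in[x_0]^{-r}A_n[z]$.

It follows that $u^\nu p^i[c^{1/p^i}]\varphi(\omega)^{-r}$ is an $A_n$-linear combination of elements $p^{i+j}[y_j]$ with $i+j\le n-1$ and
$$v(y_j)=\nu+\frac{v(c)}{p^i}-\Theta-ej>(p^j-1)(\Theta-\nu)-ej\ge0.$$
The last inequality holds because $p^j-1\ge j(p-1)$ and $(p-1)(\Theta-\nu)\ge pe-(p-1)\ge e$. So the combination lies in $W_n(\mathfrak m)$. ∎

In particular $p$, $u$ and $E$ are nilpotent in $\mathcal T$. We have $W_n(R[t^{1/p^\infty}])=A_n[t^{1/p^\infty}]$, with $[t]=t$. So for $v(c)>p^{n-1}\Theta$, the lemma and (3.1) give an $A$-algebra map
$$W_n\big((R/c)[t^{1/p^\infty}]\big)\longrightarrow\mathcal T.\tag{3.2}$$
It commutes with $\varphi$ and with evaluation at $t=0,1$.

A *$\varphi$-module of height $\le r$* is a finitely generated $\mathfrak S$-module $\mathfrak M$ with a semilinear endomorphism $\varphi$ such that $E^r\mathfrak M\subset\mathfrak S\varphi(\mathfrak M)$. It need not be free. A *$\varphi$-map* is a linear map commuting with $\varphi$.

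**Lemma 3.2 (rigidity).** Let $\mathfrak M$ have height $\le r$, and let $h_0,h_1:\mathfrak M\to A_n$ be $\varphi$-maps. Suppose there is a $\varphi$-map $H:\mathfrak M\to\mathcal T$ with $H|_{t=i}\equiv h_i\pmod{\mathfrak n}$ for $i=0,1$. Then $h_0=h_1$.

*Proof.* Write $H=\sum_aH_at^a$, a finite sum over $a\in\mathbb Z[1/p]_{\ge0}$. Then $H_{pa}\varphi=\varphi H_a$.

Suppose $H_a$ takes values in $\mathfrak n/\varphi(\mathfrak n)$. Then $H_{pa}$ kills $\varphi(\mathfrak M)$, and so it kills $E^r\mathfrak M$. Since $\varphi(\mathfrak n)=E^r\mathfrak n$ and $E$ is a nonzerodivisor in $A_n$, the map $H_{pa}$ also takes values in $\mathfrak n/\varphi(\mathfrak n)$.

For $a>0$ we have $H_{a/p^j}=0$ for large $j$. By induction, $H_a\equiv0\pmod{\mathfrak n}$ for all $a>0$. Hence $h=h_1-h_0$ takes values in $\mathfrak n$.

The ideal generated by $h(\mathfrak M)$ is therefore $\omega^r\mathfrak b$, with $\mathfrak b\subset W_n(\mathfrak m)$ finitely generated. The height condition gives $E^r\omega^r\mathfrak b\subset\varphi(\omega)^r\varphi(\mathfrak b)$, that is, $\mathfrak b\subset\varphi(\mathfrak b)$. Choose $x\in\mathfrak m$ with $\mathfrak b\subset[x]A_n$. Then $\mathfrak b\subset\bigcap_j[x^{p^j}]A_n=0$. ∎

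## 4. Proof of Fontaine's conjecture

### 4.1. Crystals

For a finite extension $L/K$ with a chosen uniformizer, let $(\mathfrak S_L,(E_L))$ be the Breuil–Kisin prism. Thus $\mathfrak S_L=W[[X]]$, $\varphi(X)=X^p$ and $\mathfrak S_L/E_L=\mathcal O_L$.

Let $\mathcal P$ be the category of bounded prisms $(P,I)$ with a map $\mathcal O_K\to P/I$, such that $P/I$ is $p$-torsion-free and $P$ receives a morphism from some $\mathfrak S_L$. It contains $(A,\ker\theta)$, on which $G_K$ acts.

By a *crystal* we mean a functor assigning to each $P\in\mathcal P$ a $P/p^n$-module $\mathcal M(P)$ with a semilinear $\varphi$, such that:

* each $\mathcal M(\mathfrak S_L)$ is a $\varphi$-module of height $\le r$ over $\mathfrak S_L$;
* every morphism $\mathfrak S_L\to P$ induces an isomorphism $P\otimes_{\mathfrak S_L}\mathcal M(\mathfrak S_L)\cong\mathcal M(P)$.

Put $U(\mathcal M)={\rm Hom}_{A,\varphi}(\mathcal M(A),A_n)$, with the action $g\cdot h=ghg^{-1}$.

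Any $\varphi$-map $\mathcal M(A)\to W_n(C^\flat)$ lands in $A_n$. Indeed, its image is $\varphi$-stable and lies in some $u^{-j}A_n$, so no Teichmüller coordinate can have negative valuation. Consequently, if
$$\mathcal M(A)[1/E]\cong U\otimes W_n(C^\flat)\tag{4.1}$$
compatibly with $\varphi$ and $G_K$, for a finite $\mathbb Z/p^n[G_K]$-module $U$, then $U(\mathcal M)={\rm Hom}(U,\mathbb Z/p^n)$.

**Proposition 4.1.** In the situations of Theorem 1(1) and (2), there are crystals satisfying (4.1) with $U=T^\vee/p^n$ and $U=H^r_{\text{ét}}(\mathfrak X_C,\mathbb Z/p^n)$ respectively.

*Proof. Lattices.* By [BS2, Theorem 5.6], the functor $\mathcal E\mapsto(\mathcal E(A)\otimes_AW(C^\flat))^{\varphi=1}$ is an equivalence from prismatic $F$-crystals in vector bundles on $\mathcal O_K$ to crystalline lattices. Let $\mathcal E$ correspond to $T^\vee$.

By Kisin's full faithfulness theorem [Ki, 2.1.12], $\mathcal E(\mathfrak S_L)$ is the contravariant Kisin module of $T|_{G_L}$. That module is $\varphi$-stable and of height $\le r$. Take $\mathcal M=\mathcal E/p^n$.

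*Cohomology.* Reductions of complexes are derived. We use the following results of [BS1, Theorems 1.8 and 15.3].

* $R\Gamma_\Delta(\mathfrak X_{P/I}/P)$ is a perfect complex, compatible with base change in $P$. Its linearized Frobenius is an isomorphism after inverting $I$.
* $R\Gamma_{\text{ét}}(\mathfrak X_C,\mathbb Z/p^n)$ is naturally the derived $\varphi$-invariants of $(R\Gamma_\Delta(\mathfrak X_{\mathcal O_C}/A)/p^n)[1/E]$.
* Let $\Delta$ be the prismatic complex of sheaves on $\mathfrak X$ relative to $\mathfrak S$. Then $\mathcal H^j(\Delta/E)\cong\Omega^j_{\mathfrak X/\mathcal O_K}$, and Frobenius factors as $\varphi^*\Delta\cong L\eta_E\Delta\to\Delta$.

Set
$$\mathcal M(P)=H^r\big(R\Gamma_\Delta(\mathfrak X_{P/I}/P)/p^n\big).$$
Every morphism $\mathfrak S_L\to P$ in $\mathcal P$ is flat. Indeed, $\mathfrak S_L$ is noetherian, $P$ is $E_L$-complete and $E_L$-torsion-free, and $P/E_L$ is flat over $\mathcal O_L$. Finite generation and the base change axiom now follow from the first item.

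A finitely generated $W_n(C^\flat)$-module with bijective semilinear $\varphi$ is the base change of its invariants, and $\varphi-1$ is surjective on it. So the second item gives (4.1).

It remains to check the height (compare [LL]). We may take $L=K$. The complex $\Delta$ is bounded, lies in degrees $\ge 0$, and has $E$-torsion-free $\mathcal H^0$. So it is represented by a bounded complex $\mathcal K$ of $E$-torsion-free sheaves in degrees $\ge0$. Recall that
$$(\eta_E\mathcal K)^j=\{x\in E^j\mathcal K^j:dx\in E^{j+1}\mathcal K^{j+1}\}.$$

Let $\mathcal F_j$ be the image of $E^j\mathcal K$ in $\mathcal K/\eta_E\mathcal K$. Then $\mathcal F_j=0$ for large $j$, and
$$\mathcal F_j/\mathcal F_{j+1}\cong(\mathcal K/E)\big/\tau^{\le j}(\mathcal K/E)\simeq\tau^{>j}(\Delta/E).$$
The sheaves $\Omega^i$ are $p$-torsion-free, so $\mathcal F_r/p^n$ has cohomology only in degrees $>r$. Hence
$$H^r\big(\mathfrak X,(E^r\mathcal K\cap\eta_E\mathcal K)/p^n\big)\to H^r\big(\mathfrak X,E^r\mathcal K/p^n\big)$$
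is surjective. Thus $E^r\mathcal M(\mathfrak S)$ lies in the image of $H^r(\mathfrak X,\eta_E\mathcal K/p^n)$. This last group is $\varphi^*\mathcal M(\mathfrak S)$, since $\varphi$ is finite flat on $\mathfrak S$. ∎

A module and its dual have the same splitting field. So Theorem 1(1) and (2) follow from the next result.

**Theorem 4.2.** Let $\mathcal M$ be a crystal such that $G_K$ acts on $U(\mathcal M)$ through a finite group ${\rm Gal}(L/K)$. If $\mu>B$, then $G^{(\mu)}$ acts trivially on $U(\mathcal M)$.

### 4.2. Proof of Theorem 4.2

Let $g\in{\rm Gal}(L/K)$ satisfy $\mu_L(g)\ge\mu$. We may assume $g\ne1$. Keep $\varpi$ and $f$ from §2, and choose a compatible system $\varpi^\flat$ of $p$-power roots of $\varpi$.

**Step 1: a Teichmüller path.** Put $y_0=g\varpi/\varpi$. Inductively, let $y_{j+1}$ be a $p$-th root of $y_j$ for which $a_{j+1}=v(y_{j+1}-1)$ is maximal. Put $a_0=v(y_0-1)$.

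In the product $y_j-1=\prod_{\xi^p=1}(y_{j+1}-\xi)$, every factor has valuation $\le a_{j+1}$. Therefore the factors with $\xi\ne1$ have valuation $\le v(1-\xi)=e_0$. This gives
$$a_j\le pa_{j+1},\qquad a_j\le a_{j+1}+e.$$
Let $\rho=(y_j)\in R$. Since $p^ja_j\to v(\rho-1)$, we obtain
$$a_0\le ei+v(\rho-1)/p^i\qquad\text{for all } i\ge0.\tag{4.2}$$

The group $G_L$ acts transitively on the compatible systems of $p$-power roots of $\varpi$. So we can lift $g$ to an element of $G_K$, still written $g$, with $g\varpi^\flat=\rho\varpi^\flat$.

Let $\mathcal R$ be the $\pi^\flat$-adic completion of $R[t^{1/p^\infty}]$, and let $\mathcal A=W(\mathcal R)$. Then $\mathcal A/E=\mathcal O_C\langle t^{1/p^\infty}\rangle$. Write $\theta$ for the quotient map. Put
$$X(t)=[\varpi^\flat]\,[1+t(\rho-1)]\in\mathcal A.$$
Then $X(0)=[\varpi^\flat]$ and $X(1)=g[\varpi^\flat]$. By (3.1), applied with $c=\rho-1$, and by (4.2), we have $v(\theta X(t)-\varpi)\ge i(g)$. Hence
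$$v\big(f(\theta X(t))\big)\ge\mu_L(g)\ge\mu.\tag{4.3}$$

**Step 2: a prismatic envelope.** Let $D=\mathfrak S[[X]]$, with $\delta(X)=0$. Let $\tilde f\in\mathfrak S[X]$ be a monic lift of $f$. Form the $\delta$-ring
$$Q_0=D\{Y\}/(EY-\tilde f)_\delta.$$
The element $\tilde f$ is a nonzerodivisor in $D/(p,E)$, with quotient $\mathcal O_L/p$ flat over $\mathcal O_K/p$. So [BS1, Proposition 3.13] applies. It says that the $(p,E)$-completion $Q$ of $Q_0$ is the prismatic envelope of $(E,\tilde f)$, and is $(p,E)$-completely flat over $\mathfrak S$. Thus $Q\in\mathcal P$.

Since $D/(E,\tilde f)=\mathcal O_L$, the inclusion $W[[X]]\subset D$ gives a morphism $\mathfrak S_L\to Q$ in $\mathcal P$.

For $i=0,1$, the assignment $X\mapsto X(i)$ defines a morphism $j_i:Q\to A$ over $\mathfrak S$. If $\iota$ denotes the restriction of $j_0$ to $\mathfrak S_L$, then the restriction of $j_1$ is $g\iota$.

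**Step 3: a path from $j_0$ to $j_1$.** Let $s=n+\alpha$. Since $\mu>B$, we can choose $b\in R$ with
$$re_0/p^\alpha<v(b)\le\mu-es.$$
By (4.3), there are $y,z\in\mathcal A$ with
$$\tilde f(X(t))=Ey+p^s[b]z.$$
Evaluating at $t=0,1$ and applying $\theta$ shows that $z(0),z(1)\in EA$. Subtract $(1-[t])z(0)+[t]z(1)$ from $z$ and adjust $y$ accordingly. We may then assume $z(0)=z(1)=0$, so that $y(i)=j_i(Y)$ for $i=0,1$.

Put $c=b^{p^s}$, so that $v(c)>p^{n-1}\Theta$. The key point is that
$$p^s[b]=V^s[c]\quad\text{vanishes in the $\delta$-ring } W(\mathcal R/c).$$
Therefore $X\mapsto X(t)$, $Y\mapsto y$ defines a map of $\delta$-$\mathfrak S$-algebras $Q_0\to W(\mathcal R/c)$. Its value at $t=i$ is the reduction of $j_i$, because both are $\delta$-maps and they agree on $D$ and on $Y$.

Truncate to length $n$ and apply (3.2). Since $p$ and $E$ are nilpotent in $\mathcal T$, the result extends to the completion. We obtain a $\varphi$-equivariant $\mathfrak S$-algebra map
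$$\lambda:Q\to\mathcal T,\qquad \lambda|_{t=i}=j_i\ \text{ in }\bar A\quad(i=0,1).$$

**Step 4: conclusion.** Let $h\in U(\mathcal M)$. The $\varphi$-map $h\circ\iota_*:\mathcal M(\mathfrak S_L)\to A_n$ has values fixed by $G_{L_\infty}$, the stabilizer of $\varpi^\flat$ in $G_L$. We claim that it lands in $\iota(\mathfrak S_L/p^n)$.

The module $\mathcal M(\mathfrak S_L)[1/X]$ is an étale $\varphi$-module. By Fontaine's theory [F2, A.1.2], it is generated by $\varphi$-invariants after extension to $\mathcal O_{\mathcal E^{\rm ur}}/p^n$, the maximal unramified extension of $W_n(k)((X))$ in $W_n(C^\flat)$. So $h\circ\iota_*$ lands in that ring. By the field of norms, the $G_{L_\infty}$-invariants of that ring are $W_n(k)((X))$.

The image has bounded pole order and is $\varphi$-stable, while $\varphi$ multiplies pole orders by $p$. So the image has no poles, which proves the claim.

Write $h\circ\iota_*=\iota\circ h_L$, and extend $h_L$ linearly to a $\varphi$-map $h_Q:\mathcal M(Q)\to Q/p^n$. Checking on the image of $\mathcal M(\mathfrak S_L)$, which generates $\mathcal M(Q)$, we find
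$$j_0\circ h_Q=h\circ j_{0*},\qquad j_1\circ h_Q=(g\cdot h)\circ j_{1*}.$$

Both $j_0$ and $j_1$ restrict to the standard embedding on $\mathfrak S$. Hence the $\varphi$-map
$$H:\mathcal M(\mathfrak S)\to\mathcal M(Q)\xrightarrow{h_Q}Q/p^n\xrightarrow{\lambda}\mathcal T$$
specializes to $h$ at $t=0$ and to $g\cdot h$ at $t=1$. By Lemma 3.2, $h$ and $g\cdot h$ agree on $\mathcal M(\mathfrak S)$. This module generates $\mathcal M(A)$, so $g\cdot h=h$. ∎

## 5. Semi-stable lattices and Ozeki's categories

**Proposition 5.1.** Let $\ell\ge0$, $T\in\mathcal C^r_\ell$ and $s\ge\ell+n+\alpha$. Then
$$\mu(T/p^n)\le1+es+\max\{e_0,\ p^{n-1-s}(\Theta-1)\}.$$

Taking $s=\ell+n+\alpha$ gives the upper bounds in Theorems 2 and 3. Indeed, the second entry of the maximum is then $re_0/p^{\ell+\alpha}-p^{-\ell-\alpha-1}$. It exceeds $e_0$ exactly when $\ell=0$ and $r\ne p^\alpha$.

If $\frac r{p-1}=p^{\alpha'}\beta'$ with $\frac1p<\beta'\le1$, then $\alpha'\ge\alpha$. Taking $\ell=0$ and $s=n+\alpha'$ gives the conjectured form of (1.1), with $p^{-n-\alpha'}$ improved to $p^{-1-\alpha'}$.

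We now prove the proposition. View $T$ as a $G_{K_\ell}$-stable lattice in a semi-stable representation $V$ of $G_K$. By [Ki, 2.1.15],
$$T={\rm Hom}_{\mathfrak S,\varphi}(\mathfrak M,A)$$
for a free $\mathfrak M$ of height $\le r$, and $\mathfrak M[1/p]$ depends only on $V$. Embed $\hat M=A\otimes_{\varphi,\mathfrak S}\mathfrak M$ in ${\rm Hom}_{\mathbb Z_p}(T,A)$ by sending $\hat x=1\otimes x$ to $h\mapsto\varphi(h(x))$. Define $a(g)\in\mathbb Z_p$ by $g\pi^\flat=\epsilon^{a(g)}\pi^\flat$.

We use two facts from Liu's theory [Li, §3], recalled in [Oz, §§2 and 3.1].

* The module $\hat M$ is $G_{K_\ell}$-stable. This is Liu's theorem over $K_\ell$, where the Kisin module of $T$ is $\mathfrak S_{K_\ell}\otimes_{\mathfrak S}\mathfrak M$.
* Let $N$ be the monodromy operator on the Breuil module of $V$. The action coming from $V$ is given in $B^+_{\rm cris}\otimes_A\hat M$ by the $p$-adically convergent series
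$$g\hat x=\sum_{j\ge0}\frac{(-a(g)\log[\epsilon])^j}{j!}N^j(\hat x).\tag{5.1}$$

**Lemma 5.2.** For $g\in G_{K_s}$, $h\in T$ and $x\in\mathfrak M$, we have $(g\cdot h)(x)\equiv g(h(x))\pmod{\mathfrak n}$ in $A_n$.

*Proof.* Let
$$\mathfrak I=\{b\in B^+_{\rm cris}:\varphi^j(b)\in{\rm Fil}^{r+1}B_{\rm dR}\text{ for all }j\ge0\}.$$
This ideal is $p$-adically closed and contains $(\log[\epsilon])^{r+1}$. By [F4, 5.1.3], $\mathfrak I\cap A=\varphi(\omega)^{r+1}A$.

The map $a:G_{K_\ell}\to p^\ell\mathbb Z_p$ is surjective. Define $\Phi:\mathbb Z_p\to\hat M/\varphi(\omega)^{r+1}\hat M$ by $\Phi(w)=g\hat x$, where $a(g)=p^\ell w$. The target embeds in $(B^+_{\rm cris}/\mathfrak I)\otimes_A\hat M$. There, by (5.1), $\Phi$ is a polynomial of degree $\le r$. Newton interpolation gives
$$\Phi(w)=\Phi(0)+\sum_{j=1}^r\binom wj\Phi_j,$$
where each $\Phi_j$ is an integer combination of $\Phi(0),\dots,\Phi(j)$.

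If $p^{n+\alpha}\mid w$ and $1\le j\le r$, then $\binom wj=\frac wj\binom{w-1}{j-1}$ is divisible by $p^n$. So for $g\in G_{K_s}$,
$$g\hat x-\hat x\in(p^n,\varphi(\omega)^{r+1})\hat M.$$
Evaluate at $g\cdot h$, apply $\varphi^{-1}$, and use $\omega^{r+1}\in\mathfrak n$. ∎

*Proof of Proposition 5.1.* Let $\mu$ exceed the stated bound, and let $g\in G^{(\mu)}$. Choose $c\in R$ with
$$p^{n-1}(\Theta-1)<v(c)\le p^s(\mu-1-es).$$

Let $j\ge s$, and let $L/K$ be any finite Galois extension containing $\pi_j$. Write the path of $\pi_j$ as $\pi_j(1+\beta)$, with $\beta\in tC[t]$. Lemma 2.1 gives $v((1+\beta)^{p^j}-1)\ge\mu-1$. By Lemma 2.2(a),
$$p^jv(\beta)\ge p^s(\mu-1-es)\ge v(c).\tag{5.2}$$
For $j=s$ this gives $v(g\pi_s/\pi_s-1)>e_0$. Since $g\pi_s/\pi_s$ is a root of unity, it equals $1$. Thus $g\in G_{K_s}$.

Let $h\in T$. Modulo $p^n$, the map $h$ takes values in $W_n(R')$ for some finitely generated $k[[\pi^\flat]]$-subalgebra $R'\subset R$. Choose a nonzero $c_1\in R$ with $v(c_1)>p^{n-1}\Theta$. Then choose $j\ge s$ such that $\varepsilon=v(c_1)/p^j\le1$.

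The ring map $R\to\mathcal O_C/p$, $x\mapsto(x^{1/p^j})^\sharp$, sends $\pi^\flat$ to $\pi_j$. It induces a $G_K$-equivariant isomorphism $R/c_1\cong\mathcal O_C/\mathfrak a_\varepsilon$. It sends $R'$ into $\mathcal O_L/p$ for some finite Galois $L$ containing $\pi_j$. Composing with the path of Lemma 2.1, we get a $k$-algebra map
$$\lambda:R'\to\mathcal O_L/p\to(\mathcal O_C/\mathfrak a_\varepsilon)[t]\cong(R/c_1)[t].$$
At $t=0$ it is the natural map, and at $t=1$ it is $g$. By (5.2), $\lambda(\pi^\flat)=\pi^\flat(1+cz)$ for some $z\in R[t]$.

Apply $W_n$ and (3.2) to get a $\varphi$-equivariant $W$-algebra map $W_n(R')\to\mathcal T$. It sends $u$ to $u[1+cz]$. This equals $u$ in $\mathcal T$, by (3.1) and Lemma 3.1 with $\nu=1$. Since $u$ is nilpotent in $\mathcal T$, the map is $\mathfrak S$-linear.

Its composite with $h$ is a $\varphi$-map $H:\mathfrak M\to\mathcal T$ with $H|_{t=0}=h$ and $H|_{t=1}=g\circ h$. By Lemmas 5.2 and 3.2, $g\cdot h\equiv h\pmod{p^nA}$. Hence $g\cdot h-h\in p^nT$. ∎

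**Remark 5.3 (the different).** The same proof applies to $g\in G_{K_s}^{(\mu')}$ whenever $\mu'>1+p^{n-1}(\Theta-1)$. Use paths over $\mathcal O_{K_s}$, which are defined modulo $\mathfrak a_{\mu'/p^s}$, and take $j$ larger. They satisfy $p^jv(\beta)\ge\mu'-1$, which replaces (5.2).

Let $L$ be the splitting field of $T/p^n$. Apply (2.1) to $LK_s/K_s$, and add $v(\mathfrak D_{K_s/K})=es+1-p^{-s}$. This gives
$$v(\mathfrak D_{L/K})<1+es+p^{n-1-s}(\Theta-1).$$
In particular it gives the bound $1+e(n+\alpha'+\beta')-p^{-n-\alpha'}$ for the different, which is the second part of the conjecture in [CL].

## 6. The bounds are attained

We construct examples over the original field $K$. We compute their ramification after passing to $\widehat{K^{\rm ur}}$.

Put $a=1+\pi$ in the crystalline case and $a=\pi$ otherwise. Put $\nu=v(a)\in\{0,1\}$.

**Lemma 6.1.** Let $s\ge1$, and let $L/K$ be a finite Galois extension containing an element $b$ with $b^{p^s}=a$. Choose $g\ne1$ with $i(g)$ maximal, and write $b(t)=b(1+\beta)$. Put $\kappa=\mu_L-\nu-es$. Then
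$$v(\beta)=v(\beta'(0))=\kappa\ge e_0.$$

*Proof.* Either $b$ or $b-1$ satisfies an Eisenstein polynomial of degree $p^s$. So $\mathcal O_{K(b)}=\mathcal O_K[b]$, with different $(p^sb^{p^s-1})$.

Write $b=Y(\varpi)$. Then $\Omega_{\mathcal O_L/\mathcal O_{K(b)}}=\mathcal O_L/(f'(\varpi),Y'(\varpi))$. Since $v(\mathfrak D_{L/K(b)})<v(f'(\varpi))$, it follows that
$$v(Y'(\varpi))=v(\mathfrak D_{L/K(b)})=v(\mathfrak D_{L/K})-v(p^sb^{p^s-1}).$$
By (2.1), $v(\beta'(0))=\kappa$. By Lemma 2.1, $v((1+\beta)^{p^s}-1)\ge\kappa+es$. Now apply Lemma 2.2(b). ∎

### 6.1. Integer-valued polynomials

For $z\in K^\times$, let $Z_j(z)$ be the set of $p^j$-th roots of $z$. Then $Z(z)=\varprojlim Z_j(z)$ is a $\mathbb Z_p(1)$-torsor. Identifying it with $\mathbb Z_p$, the group $G_K$ acts by affine maps.

Let $\Lambda_{d,\ell}(z)$ be the lattice of functions $Z(z)\to\mathbb Z_p$ that are polynomial of degree $\le d$ on each coset of $p^\ell\mathbb Z_p$. Then
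$$\Lambda_{d,\ell}(z)^\vee[1/p]\cong{\rm Sym}^d(V_z)\otimes\mathbb Q_p[Z_\ell(z)].$$
Here $V_z$ is the Kummer extension of $\mathbb Q_p$ by $\mathbb Q_p(1)$. It is semi-stable, and it is crystalline if $z$ is a unit.

**Lemma 6.2.** If $d\ge p^\alpha$, the splitting field of $\Lambda_{d,\ell}(z)/p^n$ contains $Z_{\ell+n+\alpha}(z)$.

*Proof.* Suppose $g$ acts trivially, and let $x\in Z(z)$. The indicator function of $x+p^\ell\mathbb Z_p$ shows that $gx=x+p^\ell w$ with $w\in\mathbb Z_p$. The binomial functions on this coset show that $p^n\mid\binom w{p^j}$ for $0\le j\le\alpha$.

If $p^j\mid w$, then $\binom{w-1}{p^j-1}$ is a unit by Lucas's theorem, so $p^{n+j}\mid w$. Induction on $j$ gives $p^{n+\alpha}\mid w$. ∎

Take $T=\Lambda_{r,\ell}(a)^\vee$. Lemmas 6.1 and 6.2 give
$$\mu(T/p^n)\ge\nu+e(\ell+n+\alpha)+e_0.$$
For $\ell=0$, this proves sharpness in Theorems 1 and 2 when $r=p^\alpha$.

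If $a=\pi$ and $\ell\le m$, then $Z_\ell(\pi)$ is isomorphic, as a $G_{K_\ell}$-set, to the unramified $G_K$-set $Z_\ell(1)$. So $T\in\mathcal C^r_\ell$. This completes the proof of Theorem 3.

### 6.2. Polylogarithms

It remains to treat $p^\alpha<r<p^{\alpha+1}$. Put
$$s=n+\alpha,\qquad N=p^s,\qquad\gamma=e_0/p^\alpha,\qquad\delta=en+e_0-r\gamma.$$
Then $0<\delta<en$. Fix a primitive $N$-th root of unity $\zeta$, and let $\phi(i)=\binom i{r-1}$.

Let $z\in K\setminus\{0,1\}$. The elements $1-X$ of the algebras $K[X]/(X^{p^j}-z)$ are norm-compatible. By Kummer theory and Shapiro's lemma, they define a class in $H^1(K,\mathbb Z_p[[Z(z)]](1))$. Integrating polynomials against measures, we obtain an extension
$$0\to\Lambda_{r-1,0}(z)^\vee(1)\to T_z\to\mathbb Z_p\to0.$$

The graded pieces of $T_z[1/p]$, from subobject to quotient, are $\mathbb Q_p(r),\dots,\mathbb Q_p(1),\mathbb Q_p$. Such a representation is ordinary, and ordinary representations are semi-stable [PR].

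If $z$ and $1-z$ are units, then $T_z[1/p]$ is crystalline. Indeed, the monodromy operator shifts Frobenius slopes by one, so it suffices to check that it vanishes on the subquotients formed by two consecutive pieces. The top such subquotient is $V_{1-z}$. The others are subquotients of ${\rm Sym}^{r-1}(V_z)(1)$.

The splitting field of $T_z/p^n$ contains the $p^n$-th roots of unity, so it contains $Z_s(z)$ by Lemma 6.2. The function $\phi$ has period $N$ modulo $p^n$. Pairing the extension class with $\phi$ shows that, for $y^N=z$, the splitting field also contains a $p^n$-th root of
$$\prod_{i=0}^{N-1}(1-\zeta^iy)^{\phi(i)}.\tag{6.1}$$

**Lemma 6.3.** Let $\xi^N=1$ and $l\ge 0$. If $\psi$ is an integer-valued polynomial of degree $<r+l$, then
$$v\Big(\sum_{i=0}^{N-1}\psi(i)\xi^i\Big)\ge\delta-l\gamma.$$
If $\psi=\phi$ and $\xi$ has order $p^{\alpha+1}$, the valuation equals $\delta$.

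*Proof.* The sum for $\psi(i)=\binom ij$ is the coefficient of $X^j$ in the polynomial
$$\frac{(1+X)^N-1}{\xi(1+X)-1}.$$
Give $X$ the valuation $\gamma$. The terms of the numerator have valuations $es-v(j)+j\gamma$. Their minimum is $en+e_0$, attained exactly at $j=p^\alpha$ and $j=p^{\alpha+1}$. The denominator has valuation $\le\gamma$. So the coefficient of $X^j$ in the quotient has valuation $\ge en+e_0-(j+1)\gamma$. This proves the inequality.

If $\xi$ has order $p^{\alpha+1}$, then $v(\xi-1)=\gamma$. The coefficient of $X^{r-1}$ is
$$\sum_{j=1}^{r-1}\binom Nj(-\xi)^{r-1-j}(\xi-1)^{j-r}.$$
The term $j=p^\alpha$ has valuation $\delta$, and all other terms have larger valuation. ∎

Fix $b$ with $b^N=a$. Put
$$S_h=\sum_{i=0}^{N-1}\phi(i)\zeta^{ih},\qquad\delta'=\min_{1\le h\le N}v(S_hb^h).$$
By Lemma 6.3, using $h=p^{n-1}$ for the upper bound,
$$\delta\le\delta'\le\delta+\nu p^{-\alpha-1}.\tag{6.2}$$
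Choose a root of unity $\tau\ne1$ of order prime to $p$ such that
$$v\Big(\sum_{h=1}^NS_h(\tau b)^h\Big)=\delta'.$$
All but finitely many such roots of unity have this property.

Over $K(\tau)$, put
$$T=T_{\tau^Na}\oplus T_{\tau^N}.$$
It is semi-stable with weights in $[0,r]$, and it is crystalline if $a=1+\pi$. Induction along the unramified extension $K(\tau)/K$ preserves these properties and does not decrease the largest break. So it suffices to bound $\mu(T/p^n)$ from below, and we may now take $k$ algebraically closed.

### 6.3. The ramification of $T/p^n$

Define
$$G_y(X,Y)=\prod_{i=0}^{N-1}\big(1-\zeta^iy(1+X)(1+Y)^i\big)^{\phi(i)}.$$
Let $L$ be the splitting field of $T/p^n$. By (6.1), it contains $b$, $\zeta$ and a unit $x$ with
$$x^{p^n}=w:=G_{\tau b}(0,0)/G_\tau(0,0).$$

Take $g$, $\beta$ and $\kappa$ as in Lemma 6.1, and write $\zeta(t)=\zeta(1+\eta)$. Let $\Phi_N$ be the cyclotomic polynomial. Factoring it and using Lemma 2.1 gives
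$$\mu_L\le v\big(\Phi_N(\zeta(t))\big)\le v(\eta)+v(\Phi_N'(\zeta))=v(\eta)+es-e_0.$$
Hence
$$v(\eta)\ge\kappa+\nu+e_0.\tag{6.3}$$
Lemma 2.1 also gives, in $\mathcal O_C[[t]]$,
$$x(t)^{p^n}\equiv \tilde w(t):=G_{\tau b}(\beta,\eta)/G_\tau(0,\eta)\pmod{\mathfrak a_{\mu_L}}.\tag{6.4}$$

**Claim.** The series $\tilde w(t)/w-1$ has valuation $\kappa+\delta'$, and this valuation is attained by its linear coefficient.

*Proof.* Expand formally
$$\log\frac{G_y(X,Y)}{G_y(0,0)}=\sum_{(j,l)\ne(0,0)}c_{jl}(y)X^jY^l,\qquad c_{jl}\in C\big[y,(1-y^N)^{-1}\big].$$
Then
$$\log(\tilde w(t)/w)=\sum_{j,l}c_{jl}(\tau b)\beta^j\eta^l-\sum_lc_{0l}(\tau)\eta^l.$$
Note that $1-y^N$ is a unit at $y=\tau b$ and at $y=\tau$. We use $v(j)\le(j-1)e_0\le(j-1)\kappa$ for integers $j\ge1$.

*Terms with $l=0$.* We have
$$\frac{\partial}{\partial X}\log G_y(X,0)=-\frac{\sum_{h=1}^NS_hy^h(1+X)^{h-1}}{1-y^N(1+X)^N}.$$
So $v(jc_{j0}(\tau b))\ge\delta'$, with equality for $j=1$. Therefore $v(c_{j0}(\tau b)\beta^j)\ge\delta'+\kappa$.

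*Terms with $l\ge1$.* The Taylor expansion in $y$ is
$$l\,c_{jl}(y)=-\sum_{h\ge1}y^h\binom hj\sum_{i=0}^{N-1}\phi(i)\,i\binom{ih-1}{l-1}\zeta^{ih}.$$
By Lemma 6.3, its coefficients have valuation $\ge\delta-l\gamma$. The same holds for the polynomial obtained by clearing the powers of $1-y^N$. Hence $v(lc_{jl}(y))\ge\delta-l\gamma$ at $y=\tau b$ and at $y=\tau$.

By (6.3) and $\gamma\le e_0$, every term with $l\ge1$ has valuation at least
$$\delta-l\gamma-v(l)+l(\kappa+\nu+e_0)\ \ge\ \delta+\kappa+\nu\ \ge\ \delta'+\kappa.$$

So the logarithm has valuation $\ge\kappa+\delta'>e_0$. Exponentiating gives $v(\tilde w(t)/w-1)\ge\kappa+\delta'$.

*The linear coefficient.* It equals
$$c_{10}(\tau b)\beta'(0)+\big(c_{01}(\tau b)-c_{01}(\tau)\big)\eta'(0).$$
The first summand has valuation exactly $\kappa+\delta'$. The second has larger valuation:

* If $\nu=1$, its valuation is $\ge\delta+\kappa+1>\delta'+\kappa$.
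* If $\nu=0$, then $v(b-1)>0$, so $v(c_{01}(\tau b)-c_{01}(\tau))>\delta-\gamma$. The summand then has valuation $>\delta+\kappa=\delta'+\kappa$.

This proves the claim. ∎

By (6.2) and $\delta<en$, we have $\kappa+\delta'<\kappa+\nu+es=\mu_L$. So by (6.4), the polynomial $(x(t)/x)^{p^n}-1$ also has valuation $\kappa+\delta'$, attained by its linear coefficient. Lemma 2.2(b) yields
$$\kappa+\delta'\ge en+e_0.$$
With (6.2), this gives
$$\mu(T/p^n)=\nu+es+\kappa\ \ge\ \nu+es+r\gamma-\nu p^{-\alpha-1}=B+\nu\big(1-p^{-\alpha-1}\big).$$
For $\nu=0$ this is the upper bound of §4, and for $\nu=1$ it is the upper bound of §5. Theorems 1 and 2 are proved. ∎
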